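\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\psum}{\sideset{}{'}\sum}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{discussion}{Discussion}
\numberwithin{equation}{section}

\title[Minimising cones in an unstable free boundary problem]{Energy minimising cones\\ in an unstable free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification.} Primary 35R35, Secondary 35J61, 49Q20, 53C40.}

\begin{document}
\maketitle

\begin{abstract}
We study singular points of energy minimisers for
$$\Delta u=-\chi_{\{u>0\}}+c,\qquad 0\le c\le 1 .$$
This is the unstable obstacle problem for $c=0$ and the unstable two-phase membrane problem for $c=1/2$.

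At the stable singularities known so far the second derivatives of $u$ are unbounded. We show that there is a second kind of singularity, with a critical dimension of its own. There are explicit global minimisers which are homogeneous of degree two and of class $C^{1,1}$, and whose free boundary is a singular cone. They exist in $\R^{14}$ for every $c$, and in $\R^8$ for $c=1/2$. They are built on Cartan's isoparametric cubics.

Up to dimension six we prove that no homogeneous minimiser exists, for any $c$. The proof expands $\chi_{\{u>0\}}$ in spherical harmonics and needs no regularity of the free boundary. Hence in these dimensions the free boundary of a minimiser is regular wherever the minimiser is $C^{1,1}$, and no entire minimiser has quadratic growth. In general, singular points of the new kind form a set of dimension at most $n-7$.
\end{abstract}

\tableofcontents

\section{Introduction}

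Let $0\le c\le1$. This paper is about the singularities of energy minimising solutions of
\begin{equation}\label{main}
\Delta u=-\chi_{\{u>0\}}+c\qquad\text{in }\Omega\subset\R^n .
\end{equation}
The energy is
$$
J(u)=\int \tfrac12|\nabla u|^2-W(u),\qquad W(u)=(1-c)u^++cu^- .
$$
For $c=0$ this is the unstable obstacle problem from solid combustion \cite{MW}. For $c=1/2$ it is the unstable two-phase membrane problem \cite{ST}, with $W(u)=|u|/2$. For any $c$, adding to $u$ a function $\psi$ with $\Delta\psi=-c$ gives the unstable obstacle problem with obstacle $\psi$ \cite{Minne}. Equations of this type also govern composite membranes \cite{CKT} and bang-bang optimal controls \cite{FMP}.

The free boundary $\{u=0\}$ is a hypersurface near each of its points where $\nabla u\neq0$. We call such points \emph{regular} and the remaining free boundary points \emph{singular}. Let us recall what is known for $c=0$. Monneau and Weiss \cite{MW} proved that minimisers in the plane have no singular points. Their argument in higher dimensions had a gap, noticed in \cite{CKT}. Andersson and Weiss \cite{AW} found non-minimising solutions that are not $C^{1,1}$. Andersson, Shahgholian and Weiss \cite{ASW} then asked whether energy minimising singularities exist. They constructed a stable one in $\R^3$ and described the singular points in $\R^3$ at which $u$ grows faster than quadratically; see \cite{ASW2} for higher dimensions. At these points $u$ behaves like $|\log|x||$ times a harmonic polynomial, and the nonlinearity is a lower order term.

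The blow-up analysis of \cite{MW} leaves room for exactly one other kind of singular point of a minimiser (Proposition \ref{dich} below). At such a point the rescalings $r^{-2}u(x^0+rx)$ stay bounded, the nonlinearity survives, and the limits are global minimisers which are homogeneous of degree two. We call these limits \emph{minimising cones}. An unstable homogeneous solution in the plane is given in \cite{ASW}. To our knowledge no minimising cone has been found in any dimension, and minimising cones have been excluded only in the plane. Three questions arise.
\begin{enumerate}
\item Can a minimiser of class $C^{1,1}$ have a singular free boundary?
\item Up to which dimension are all singular points of minimisers of the type studied in \cite{ASW}?
\item Are there entire minimisers with quadratic growth?
\end{enumerate}
For minimal hypersurfaces the existence of minimising cones was settled by Simons \cite{Simons} and by Bombieri, De Giorgi and Giusti \cite{BDG}. For the one-phase Bernoulli problem see \cite{CJK,JS,DJ} and the recent preprint \cite{OAI}. We prove theorems of both kinds, non-existence and existence, for (\ref{main}).

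\medskip
{\bf Main results:}
{\em
\begin{enumerate}
\item There is no minimising cone if $n\le6$, for any $c\in[0,1]$ (Theorem \ref{none}).
\item For $c=1/2$ there is a minimising cone in $\R^8$. It is of class $C^{1,1}$, and its free boundary is the set of singular matrices in the space of trace-free Hermitian $3\times3$ matrices (Theorem \ref{eight}).
\item For every $c\in[0,1]$, in particular for the unstable obstacle problem, there is a minimising cone in $\R^{14}$ of class $C^{1,1}$ with an isolated singular point (Theorem \ref{fourteen}).
\item If $n\le6$, a minimiser grows faster than quadratically at each of its singular points. If $n\ge7$, the singular points where it does not form a set of Hausdorff dimension at most $n-7$ (Theorem \ref{structure}).
\item If $n\le6$, no entire minimiser has quadratic growth. If $n\ge14$, or if $n\ge8$ and $c=1/2$, there are such minimisers, even with regular free boundary (Theorem \ref{entire}).
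\end{enumerate}}

Thus the first dimension $n^*(c)$ containing a minimising cone satisfies
$$
7\le n^*(c)\le14,\qquad n^*(1/2)\in\{7,8\}.
$$
We do not determine it exactly. In particular the case $n=7$ remains open.

\begin{discussion}
Write a cone as $u=r^2\phi(\theta)$. Its second variation contains the potential $1/|\nabla\phi|$ on $\{\phi=0\}$. The usual way to prove instability is to find a subsolution built from derivatives of $u$. No pointwise argument of this kind can be expected here, because large harmonic quadratic polynomials nearly solve (\ref{main}) and make this potential small.

We start instead from the idea of \cite{ASW} to expand $\chi=\chi_{\{\phi>0\}}$ in spherical harmonics. In \cite{ASW} the component of degree two produces the logarithm. For a cone this component must vanish. The other components of $\chi$ determine $\phi$ up to a harmonic quadratic polynomial, which we cannot control. We therefore write the second variation in a dual form in which $\phi$ no longer appears (Lemma \ref{second}). It bounds an $H^{-1}$ norm of the perimeter measure $|\nabla\chi|$ from above by the Fourier coefficients of $\chi$. Lower bounds come from the heat flow, in the spirit of Ledoux \cite{Ledoux}, and from the fact that $\chi$ takes only two values. One perturbation of finite size keeps the volume of $\{\phi>0\}$ away from $0$ and $1$. A linear programming argument in the style of \cite{DGS} then shows that these inequalities are incompatible for $n=6$.

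The inequalities also indicate where to look for examples: $\chi$ should be concentrated in degree three, and $|\nabla\phi|$ should be constant on the free boundary. This leads to Cartan's cubics \cite{Cartan}. They were used before by Nadirashvili, Tkachev and Vl\u adu\c t \cite{NTV} to construct singular solutions of fully nonlinear equations. Hardy's inequality and a rearrangement reduce minimality to the sign of one function of one variable. All numerical inequalities in the paper can be checked by hand.
\end{discussion}

\noindent{\bf Plan of the paper.}\\
Section \ref{back} collects basic properties of minimisers. In Section \ref{fourier} we derive two inequalities for the Fourier coefficients of $\chi$, and in Section \ref{six} we use them to exclude cones up to dimension six. Section \ref{crit} contains the criterion for minimality, which we apply in Sections \ref{sec8} and \ref{sec14}. The consequences for singular sets and entire minimisers are drawn in Section \ref{cons}. Two elementary calculations are deferred to the Appendix.

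\section{Notation}
We write $\Sp=\partial B_1\subset\R^n$, $x=r\theta$ with $\theta\in\Sp$, and $a^\pm=\max(\pm a,0)$. Integrals and norms on $\Sp$ in Sections \ref{fourier} and \ref{six} refer to the invariant \emph{probability} measure. The eigenvalues of $-\Delta_\Sp$ are $\lambda_k=k(k+n-2)$. The symbol $\sum'$ denotes summation over $k=1,3,4,5,\dots$. For $n\ge3$,
$$
\mu=(n-2)^2/4
$$
is the best constant in Hardy's inequality $\int_0^\infty f'^2r^{n-1}\ge\mu\int_0^\infty f^2r^{n-3}$. It is not attained, and it is approached by non-negative $f\in C_c^\infty(0,\infty)$.

A function $u\in W^{1,2}_{\rm loc}(\Omega)$ is a \emph{minimiser} if no compactly supported perturbation $w\in W^{1,2}(\Omega)$ lowers $J$. Replacing $u$ by $-u$ replaces $c$ by $1-c$. Finally, we set
$$
\N(a,b)=(a+b)^+-a^+-\chi_{\{a>0\}}\,b .
$$
For $b\ge0$ we have $\N(a,b)=(b-a^-)^+\chi_{\{a\le0\}}$ and $\N(a,-b)=(b-a)^+\chi_{\{a>0\}}$.

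\section{General Background}\label{back}

\begin{lem}\label{basic}
(i) A minimiser solves (\ref{main}), and its zero set has measure zero.\\
(ii) A solution $u$ of (\ref{main}) satisfies
\begin{equation}\label{excess}
J(u+w)-J(u)=\frac12\int|\nabla w|^2-\int\N(u,w)
\end{equation}
for all compactly supported $w\in W^{1,2}$.\\
(iii) A sequence of minimisers which is locally bounded in $L^2$ has a subsequence converging in $C^1_{\rm loc}$ to a minimiser.\\
(iv) $u$ is a minimiser in $\R^n$ if and only if $(x,y)\mapsto u(x)$ is a minimiser in $\R^{n+1}$.
\end{lem}
\begin{proof}
For $w\ge0$, the one-sided derivatives of $J(u\pm\epsilon w)$ at $\epsilon=0$ give
$$
\chi_{\{u\ge0\}}-c\le-\Delta u\le\chi_{\{u>0\}}-c .
$$
This proves (i). Testing (\ref{main}) with $w$ gives (ii). Statement (iii) follows from $W^{2,p}$-estimates, by passing to the limit in $J(u_j+w)\ge J(u_j)$. In (iv), one direction follows by integrating over slices. For the other, use the perturbation $w(x)\min(1,(R-|y|)^+)$, divide by $R$ and let $R\to\infty$.
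\end{proof}

For a minimiser $u$ and a point $x^0$ put $u_r(x)=r^{-2}u(x^0+rx)$ and
$$
\Phi_{x^0}(r)=\int_{B_1}\big(|\nabla u_r|^2-2W(u_r)\big)-2\int_{\partial B_1}u_r^2 .
$$
Differentiation and an integration by parts give the monotonicity formula of Weiss \cite{Weiss},
\begin{equation}\label{mono}
r\,\Phi_{x^0}'(r)=2\int_{\partial B_1}(x\cdot\nabla u_r-2u_r)^2\ge0 .
\end{equation}
For $c=0$ the next statement follows from \cite[Proposition 5.1]{MW}. We include the proof to cover all $c$.

\begin{prop}\label{dich}
Let $x^0$ be a singular point of a minimiser $u$, and let $M_r=\|u_r\|_{L^2(\partial B_1)}$.\\
(i) If $\Phi_{x^0}(0+)=-\infty$, then $M_r\to\infty$, and every limit of $u_r/M_r$ is a non-zero homogeneous harmonic polynomial of degree two.\\
(ii) If $\Phi_{x^0}(0+)>-\infty$, then $u_r$ is locally bounded as $r\to0$, and every limit is a minimising cone.
\end{prop}
\begin{proof}
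Since $\Phi=\Phi_{x^0}$ is bounded above for small $r$ and $0\le W(u)\le|u|$, we have $\|u_r\|_{W^{1,2}(B_1)}\le C(1+M_r)$. Suppose that $M_{r_j}\to\infty$. A subsequence of $u_{r_j}/M_{r_j}$ converges weakly in $W^{1,2}(B_1)$, and in $C^1_{\rm loc}(B_1)$, to a harmonic function $p$. It satisfies $p(0)=|\nabla p(0)|=0$, $\int_{\partial B_1}p^2=1$ and $\int_{B_1}|\nabla p|^2\le2$. Hence $p$ is homogeneous of degree two.

In case (i) we have $M_r\to\infty$, since otherwise $\Phi$ would be bounded below. This proves (i). In case (ii) we use $-u\Delta u=W(u)$ to write
$$
\Phi(r)=\int_{\partial B_1}u_r(x\cdot\nabla u_r-2u_r)-\int_{B_1}W(u_r).
$$
Suppose again that $M_{r_j}\to\infty$, and integrate over $(r_j/2,r_j)$ with respect to $dr/r$. The left side stays bounded. By (\ref{mono}) the first term on the right contributes $o(M_{r_j})$. The second contributes at most $-c_0M_{r_j}$ with $c_0>0$, because $p$ changes sign. This is a contradiction, so $M_r$ is bounded. Limits of $u_r$ are minimisers with constant $\Phi$, and hence homogeneous by (\ref{mono}).
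\end{proof}

We call $x^0$ \emph{superquadratic} in case (i) and \emph{quadratic} in case (ii). Note that the zero function is not a minimiser, by Lemma \ref{basic} (i).

\section{Fourier Expansion on a Minimising Cone}\label{fourier}

In this section $n\ge3$ and $u=r^2\phi(\theta)$ is a minimising cone. Then $\phi\in W^{2,p}(\Sp)$ for all $p<\infty$, $\phi\neq0$ almost everywhere, and
\begin{equation}\label{sphere}
-\Delta_\Sp\phi-2n\phi=\chi-c,\qquad \chi:=\chi_{\{\phi>0\}} .
\end{equation}
Let $\chi=\sum_{k\ge0}\chi_k$ be the expansion in spherical harmonics, and put
$$
v=\int_\Sp\chi,\qquad a_k=\int_\Sp\chi_k^2,\qquad I=\int_\Sp\chi\,(-\Delta_\Sp\phi).
$$
Integrating (\ref{sphere}) gives $2n\int_\Sp\phi=c-v$. Since $0\le c\le1$, this excludes $v=0$ and $v=1$. Next, $\lambda_k-2n=(k-2)(k+n)$. Therefore $\chi_2=0$, and for $k\ne0,2$ the component of $\phi$ of degree $k$ is $\chi_k/(\lambda_k-2n)$. Using $\phi^-=\chi\phi-\phi$ we obtain
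\begin{equation}\label{ident}
\begin{gathered}
\psum a_k=v(1-v),\qquad I=\psum\frac{\lambda_ka_k}{\lambda_k-2n},\\
\int_\Sp\phi^-=\psum\frac{a_k}{\lambda_k-2n}+\frac{(1-v)(v-c)}{2n}.
\end{gathered}
\end{equation}
The component of $\phi$ of degree two does not enter these formulas.

Our first inequality comes from a perturbation of finite size.

\begin{lem}\label{first}
$\displaystyle\psum\frac{a_k}{(k-2)(2k+n-2)}\ge\frac{(1-v)^2}{n(n-2)}-\frac{(1-v)(v-c)}{2n}.$
\end{lem}
\begin{proof}
Let $D=B_1\cap\{u\le0\}$, and let $w>0$ be the Newtonian potential of $D$, so that $-\Delta w=\chi_D$. Use $(w-\epsilon)^+$ in (\ref{excess}) and let $\epsilon\to0$. Since $\N(u,w)\ge(w-u^-)\chi_D$ and $\int|\nabla w|^2=\int_Dw$, we get
$$
\int_{B_1}u^-\ge\frac12\int_Dw .
$$
On harmonics of degree $k$ the radial Green function of $-\Delta$ is
$$
\frac{1}{2k+n-2}\,\frac{\min(r,r')^k}{\max(r,r')^{k+n-2}} .
$$
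Its integral over $(0,1)^2$ against $(rr')^{n-1}dr\,dr'$ equals $2/\big((2k+n-2)(k+n)(n+2)\big)$. As $\chi_D=1-\chi$ in $B_1$, it follows that
$$
\int_\Sp\phi^-\ge\frac{(1-v)^2}{n(n-2)}+\psum\frac{a_k}{(2k+n-2)(k+n)} .
$$
Now insert (\ref{ident}), and note that $\frac1{k-2}-\frac1{2k+n-2}=\frac{k+n}{(k-2)(2k+n-2)}$.
\end{proof}

The second inequality is the dual form of the second variation. We derive it directly from (\ref{excess}), so the set $\{\phi=0\}$ is allowed to be singular.

\begin{lem}\label{second}
The function $\chi$ has bounded variation, and the measure $\sigma=|\nabla\chi|$ satisfies
$$
\int_0^\infty e^{-\mu t}\,\big\|e^{t\Delta_\Sp/2}\sigma\big\|^2_{L^2(\Sp)}\,dt\le I .
$$
\end{lem}
\proof
Let $w>0$ be smooth on $\Sp$, and set
$$
\|w\|_\mu^2=\int_\Sp|\nabla w|^2+\mu w^2,\qquad E(\epsilon)=\frac2{\epsilon^2}\int_\Sp(\epsilon w-\phi)^+\chi .
$$
For $0\le f\in C_c^\infty(0,\infty)$, the perturbation $-\epsilon f(r)w(\theta)$ in (\ref{excess}) gives
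$$
\int_{\{f>0\}} E(\epsilon fr^{-2})\,f^2r^{n-3}dr\le\int_0^\infty f'^2r^{n-1}dr\int_\Sp w^2+\int_0^\infty f^2r^{n-3}dr\int_\Sp|\nabla w|^2 .
$$
By Fatou's lemma and the sharpness of Hardy's inequality,
\begin{equation}\label{Ebound}
\liminf_{\epsilon\to0}E(\epsilon)\le\|w\|_\mu^2 .
\end{equation}

Let $\beta(s)=0$ for $s\le0$ and $\beta(s)=1-((1-s)^+)^2$ for $s\ge0$. The functions $\chi^\epsilon=\beta(\phi/(\epsilon w))$ converge boundedly to $\chi$, and
$$
\nabla\chi^\epsilon=K_\epsilon\nabla\phi+O(1)\chi_{\{0<\phi<\epsilon w\}},\qquad K_\epsilon=\frac{2(\epsilon w-\phi)^+\chi}{\epsilon^2w^2}.
$$
The error term tends to zero in $L^1$. Hence
$$
\int_\Sp K_\epsilon|\nabla\phi|^2=\int_\Sp\chi^\epsilon(-\Delta_\Sp\phi)+o(1)\to I,\qquad\text{while}\qquad\int_\Sp K_\epsilon w^2=E(\epsilon).
$$
The Cauchy--Schwarz inequality and (\ref{Ebound}) yield $\liminf_{\epsilon\to0}\int_\Sp w|\nabla\chi^\epsilon|\le I^{1/2}\|w\|_\mu$. By lower semicontinuity $\chi$ has bounded variation, and
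\begin{equation}\label{dual}
\Big(\int_\Sp w\,d\sigma\Big)^2\le I\,\|w\|_\mu^2 .
\end{equation}

Since $0<v<1$ we have $\sigma\ne0$. For $\tau>0$ the function $w=\int_\tau^\infty e^{-\mu t}e^{t\Delta_\Sp}\sigma\,dt$ is therefore smooth and positive. Its components are $e^{-(\lambda_k+\mu)\tau}\sigma_k/(\lambda_k+\mu)$, so $\|w\|^2_\mu\le\int_\Sp w\,d\sigma$. Thus (\ref{dual}) gives $\int_\Sp w\,d\sigma\le I$, and the lemma follows as $\tau\to0$.
\qed

\section{Non-existence of Minimising Cones up to Dimension Six}\label{six}

For $n=6$ the zonal harmonic of degree $k$, normalised by $Z_k(0)=1$, is
\begin{equation}\label{zonal}
Z_k(\vartheta)=\frac{3}{(k+1)(k+3)\sin^2\vartheta}\Big(\frac{\cot\vartheta\,\sin((k+2)\vartheta)}{k+2}-\cos((k+2)\vartheta)\Big).
\end{equation}
With $\lambda_k=k(k+4)$ we define, for $k\neq0,2$,
\begin{gather*}
R_k=3e^{-6/25}\Big(\frac{64}{3\pi}\big(1-Z_k(\pi/4)\big)-3\Big),\qquad S_k=\frac{12}{\lambda_k-12}+e^{-3\lambda_k/50},\\
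T_k=1+Z_k(\pi/4)-2Z_k(\pi/8).
\end{gather*}
The following lemma is proved in the Appendix.

\begin{lem}\label{table}
For $0\le\epsilon\le0.09$,
$$
S_k-(0.16+\epsilon)R_k+0.3\,T_k\le
\begin{cases}\phantom{-}0.47-6.6\,\epsilon,&k=1,3,\\ -0.81-6.6\,\epsilon,&k\ge4 .\end{cases}
$$
\end{lem}

\begin{thm}\label{none}
Let $n\le6$ and $0\le c\le1$. Then there is no minimising cone in $\R^n$.
\end{thm}
\begin{proof}
Suppose that $u$ is one. By Lemma \ref{basic} (iv) we may assume $n=6$, so that $\mu=4$. Replacing $u$ by $-u$ and $c$ by $1-c$ if necessary, we may assume $v\le1/2$. Put
$$
V=v(1-v),\qquad b_k=a_k/V,\qquad L=\sigma(\Sp).
$$
Then $b_k\ge0$ and $\sum'b_k=1$.

\smallskip
\noindent{\bf Step 1:} {\sl Consequences of $\chi\in\{0,1\}$.}
Let $\gamma$ be a unit speed geodesic of $\Sp$ whose initial point and direction are chosen uniformly at random. By the Funk--Hecke formula,
$$
\rho(\vartheta):=\tfrac12\,\mathbb E\,|\chi(\gamma(\vartheta))-\chi(\gamma(0))|=\tfrac12\,\mathbb E\,|\chi(\gamma(\vartheta))-\chi(\gamma(0))|^2=V\psum b_k\big(1-Z_k(\vartheta)\big).
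$$
Clearly $\rho(\pi)\le v$. Since $Z_k(\pi)=(-1)^k$, this gives
\begin{equation}\label{odd}
b_1+b_3\le\frac1{2(1-v)} .
\end{equation}
The geodesic flow preserves the law of $\gamma$. So the triangle inequality gives $\rho(\pi/4)\le2\rho(\pi/8)$, that is
\begin{equation}\label{tri}
\psum b_kT_k\ge0 .
\end{equation}
The mean of $|\xi_1|$ over unit vectors $\xi\in\R^5$ is $3/8$. Hence $\mathbb E|f(\gamma(\vartheta))-f(\gamma(0))|\le\frac38\vartheta\int_\Sp|\nabla f|$ for smooth $f$. By approximation $\rho(\vartheta)\le\frac3{16}\vartheta L$, and for $\vartheta=\pi/4$ we obtain
\begin{equation}\label{crofton}
\frac LV\ge\frac{64}{3\pi}\psum b_k\big(1-Z_k(\pi/4)\big).
\end{equation}

\noindent{\bf Step 2:} {\sl $v>1/5$.}
Since $c\ge0$, Lemma \ref{first} gives
$$
\frac1v-3\le\psum\frac{12\,b_k}{k^2-4}\le1+\frac75\,b_3 .
$$
If $v\le1/5$, then $b_3\le5/8$ by (\ref{odd}). This gives $1/v\le39/8<5$, a contradiction.

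\smallskip
\noindent{\bf Step 3:} {\sl The second variation.}
The Ricci curvature of $\Sp$ equals $4$. The Bakry--\'Emery estimate \cite[Chapter 3]{BGL} therefore states that $|\nabla e^{t\Delta_\Sp}f|\le e^{-4t}e^{t\Delta_\Sp}|\nabla f|$. It extends by approximation to $f=\chi$. Consequently
$$
e^{-4t}\|e^{t\Delta_\Sp/2}\sigma\|^2\ge\|\nabla e^{t\Delta_\Sp/2}\chi\|^2=\psum\lambda_ke^{-\lambda_kt}a_k .
$$
We use this bound for $t\le3/50$. For $t\ge3/50$ we use $\|e^{t\Delta_\Sp/2}\sigma\|^2\ge L^2$. Lemma \ref{second} and (\ref{ident}) then give
$$
\psum a_k\big(1-e^{-3\lambda_k/50}\big)+\tfrac14e^{-6/25}L^2\le\psum a_k\Big(1+\frac{12}{\lambda_k-12}\Big).
$$
In other words, $\frac14e^{-6/25}V(L/V)^2\le\sum'b_kS_k$. Since $(L/V)^2\ge12L/V-36$, we conclude from (\ref{crofton}) that
\begin{equation}\label{stab}
\psum b_k(S_k-VR_k)\ge0 .
\end{equation}

\noindent{\bf Step 4:} {\sl Conclusion.}
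By Step 2, $\epsilon:=V-0.16$ lies in $[0,0.09]$. Add $0.3$ times (\ref{tri}) to (\ref{stab}), and apply Lemma \ref{table} and then (\ref{odd}). We get
$$
0\le1.28\,(b_1+b_3)-0.81-6.6\,\epsilon\le g(v):=\frac{0.64}{1-v}-0.81-6.6\,\big(v(1-v)-0.16\big).
$$
The function $g$ is convex, with $g(1/5)=-0.01$ and $g(1/2)=-0.124$. So $g<0$ on $[1/5,1/2]$, a contradiction.
\end{proof}

\section{A Criterion for Minimality}\label{crit}

Let $m=2$ or $m=4$, and let $n=3m+2$. We identify $\R^n$ with the space of trace-free Hermitian $3\times3$ matrices $X$, complex if $m=2$ and quaternionic if $m=4$. The norm is given by $|X|^2=\operatorname{tr}X^2$. Cartan's cubic \cite{Cartan} is $F(X)=\sqrt6\operatorname{tr}X^3$. It satisfies
$$
\Delta F=0,\qquad|\nabla F|^2=9|X|^4 .
$$
On $\Sp$ it follows that $F=\cos s$ for a function $s$ with values in $[0,\pi]$, and that
$$
|\nabla s|=3,\qquad\Delta_\Sp s=9m\cot s\qquad\text{in }\{0<s<\pi\}.
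$$
The gradient flow of $s$ identifies $\{0<s<\pi\}$, which has full measure, with $(0,\pi)\times\{s=\pi/2\}$. In these coordinates $|\nabla\omega|\ge3|\partial_s\omega|$ for every function $\omega$. The surface measure is the product of a measure on $\{s=\pi/2\}$ and
$$
d\nu=\sin^ms\,ds .
$$
For functions of $s$ alone, equation (\ref{sphere}) reads
\begin{equation}\label{ode}
-9(\phi''+m\cot s\,\phi')-2n\phi=\chi_{\{\phi>0\}}-c .
\end{equation}

Note that $\mu=9m^2/4$. Let $G(s,s')$ be the Green function, with respect to $\nu$, of
$$
\mathcal L=-9(\partial_s^2+m\cot s\,\partial_s)+\mu .
$$
We write $[s,s']$ for the interval between $s$ and $s'$, in either order.

\begin{prop}\label{criterion}
Let $\phi$ be a $C^{1,1}$ function of $\cos s$ which solves (\ref{ode}), is strictly decreasing in $s$, and vanishes at $s_0\in(0,\pi)$. Put
$$
\Psi(s)=\int_{[s,s_0]}G(s,s')\,d\nu(s'),\qquad H(s_1)=\int_{[s_1,s_0]}\big(|\phi|-\Psi\big)\,d\nu .
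$$
If $H\ge0$ on $[0,\pi]$, then $u=r^2\phi$ is a minimising cone. Moreover $J(u+w)>J(u)$ for every compactly supported $w\neq0$.
\end{prop}
\begin{proof}
For a function $\omega$ of $s$ define
$$
\mathcal G(\omega)=\int_0^\pi\Big(\frac92\omega'^2+\frac\mu2\omega^2-\N(\phi,\omega)\Big)d\nu .
$$
We first show that $\mathcal G\ge0$. Let $\psi=\phi+\omega$. By (\ref{ode}), $\mathcal G(\omega)$ differs by a constant from
$$
\int_0^\pi\Big(\frac92\psi'^2+\frac\mu2\psi^2-\psi^++c\psi-(\mu+2n)\phi\psi\Big)d\nu .
$$
Regard $\psi$ as a zonal function on the $(m+1)$-sphere, and replace it by its symmetric decreasing rearrangement. Since $\phi$ is decreasing, the P\'olya--Szeg\H o and Hardy--Littlewood inequalities \cite{Baernstein} show that the last integral does not increase. So we may assume that $\{\psi>0\}$ is an interval with endpoints $0$ and $s_1$.

Let $\delta=\chi_{\{\psi>0\}}-\chi_{\{\phi>0\}}$. Then $\delta=\pm\chi_{[s_1,s_0]}$ almost everywhere, and $\N(\phi,\omega)=\delta\omega-|\delta||\phi|$. Minimising the resulting quadratic expression in $\omega$ and using the symmetry of $G$, we obtain
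$$
\mathcal G(\omega)\ge\int|\delta||\phi|\,d\nu-\frac12\int\delta\,\mathcal L^{-1}\delta\,d\nu=H(s_1)\ge0 .
$$

Now let $w\in C_c^\infty(\R^n)$ and write $w=r^2\omega$. Apply $\mathcal G\ge0$ for each fixed $r$ along each flow line of $\nabla s$, and integrate. Since $\N(u,w)=r^2\N(\phi,\omega)$, formula (\ref{excess}) gives
$$
J(u+w)-J(u)\ge\frac12\int_{\R^n}\Big(|\partial_rw|^2-\mu\frac{w^2}{r^2}\Big).
$$
By density this holds for all compactly supported $w\in W^{1,2}$. By Hardy's inequality the right side is positive unless $w=0$.
\end{proof}

\section{A Minimising Cone in $\R^8$}\label{sec8}

\begin{thm}\label{eight}
Let $m=2$ and $c=1/2$. Define
$$
\phi(s)=\frac1{32}\Big(\frac{2\sin(5s/3)}{\sin s}-1\Big)\quad\text{for }0\le s\le\frac\pi2,\qquad\phi(\pi-s)=-\phi(s).
$$
Then $u=r^2\phi$ is of class $C^{1,1}$ in $\R^8$. In every ball it is the unique minimiser of $\int|\nabla u|^2-|u|$ with its own boundary values. Its free boundary is $\{\det X=0\}$, and the origin is its only singular point.
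\end{thm}
\begin{proof}
For $m=2$ and any function $y$ we have
\begin{equation}\label{liouville}
(\partial_s^2+2\cot s\,\partial_s)\frac{y}{\sin s}=\frac{y''+y}{\sin s}.
\end{equation}
So the left side of (\ref{ode}) equals $1/2$ on $(0,\pi/2)$. The quotient $\sin(5s/3)/\sin s$ is smooth as a function of $\cos s$. Its derivative is negative on $(0,\pi/2]$, because $x\cot x$ decreases on $(0,\pi)$. Moreover $\phi(\pi/2)=0$. Hence the odd extension is a $C^{1,1}$ solution of (\ref{ode}) with $s_0=\pi/2$. Since $\operatorname{tr}X^3=3\det X$, the statements about the free boundary follow.

Here $\mu=9$, and (\ref{liouville}) shows that
$$
G(s,s')=\frac{s(\pi-s')}{9\pi\sin s\sin s'}\qquad\text{for }s\le s' .
$$
By symmetry it suffices to consider $s_1\le\pi/2$. For such $s_1$ we find
$$
H(s_1)=\int_{s_1}^{\pi/2}h(s)\sin s\,ds,
$$
where
\begin{equation}\label{hdef}
h(s)=\frac1{32}\Big(2\sin\frac{5s}3-\sin s\Big)-\frac s{9\pi}\big((\pi-s)\cos s+\sin s-1\big).
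\end{equation}
The theorem now follows from Proposition \ref{criterion} and the next lemma, which is proved in the Appendix.
\end{proof}

\begin{lem}\label{hlem}
For the function $h$ in (\ref{hdef}), $\int_{s_1}^{\pi/2}h(s)\sin s\,ds\ge0$ for all $s_1\in[0,\pi/2]$.
\end{lem}

\section{Minimising Cones in $\R^{14}$}\label{sec14}

\begin{thm}\label{fourteen}
Let $m=4$ and $0\le c\le1$. There is a minimising cone $u\in C^{1,1}(\R^{14})$ whose free boundary is $\{F(X)=t_0|X|^3\}$, with $|t_0|<0.24$. The origin is its only singular point. In every ball $u$ is the unique minimiser with its own boundary values.
\end{thm}
\begin{proof}
By symmetry we may assume $c\le1/2$. We use the variable $t=\cos s$.

\smallskip
\noindent{\bf Step 1:} {\sl Construction.}
The homogeneous equation belonging to (\ref{ode}) is
$$
(1-t^2)Q''-5tQ'+\tfrac{28}9Q=0 .
$$
Its solution which is regular at $t=1$, with $Q(1)=1$, is
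$$
Q(t)={}_2F_1\big(-\tfrac23,\tfrac{14}3;\tfrac52;\tfrac{1-t}2\big).
$$
Equivalently, $Q(\cos s)$ is given by (\ref{zonal}) with $k=2/3$. All coefficients of the series after the first are negative. Therefore $Q'>0$, $Q''<0$ and $Q'''>0$ on $(-1,1]$. From (\ref{zonal}) and the equation,
$$
Q(0)=\tfrac{27}{110},\qquad Q'(0)=\tfrac{9\sqrt3}{16},\qquad Q''(0)=-\tfrac{42}{55},\qquad Q'(1)=\tfrac{28}{45}.
$$
Since $Q'''>0$,
$$
Q(-0.24)\le Q(0)-0.24\,Q'(0)+\tfrac12(0.24)^2Q''(0)<0 .
$$
So $Q$ has a zero $-t_*$ with $0<t_*<0.24$. The weighted Wronskian
$$
(1-t^2)^{5/2}\big(Q'(t)Q(-t)+Q(t)Q'(-t)\big)
$$
is constant, with value $\kappa=2Q(0)Q'(0)$. We note that $28\kappa<13.4$.

For $t_0\in[0,t_*]$ put
$$
A_\pm=\frac{(1-t_0^2)^{5/2}Q'(\mp t_0)}{28\kappa},\qquad
\phi=\begin{cases}\phantom{-}A_+\big(Q(t)-Q(t_0)\big),&t\ge t_0,\\ -A_-\big(Q(-t)-Q(-t_0)\big),&t\le t_0.\end{cases}
$$
Then $\phi\in C^{1,1}([-1,1])$ and $d\phi/dt>0$. The left side of (\ref{ode}) equals $28A_+Q(t_0)$ for $t>t_0$, and $-28A_-Q(-t_0)$ for $t<t_0$. By the Wronskian identity these two constants differ by $1$. Hence $\phi$ solves (\ref{ode}) with $c=28A_-Q(-t_0)$. This number is $1/2$ for $t_0=0$ and $0$ for $t_0=t_*$. By continuity every $c\in[0,1/2]$ occurs.

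\smallskip
\noindent{\bf Step 2:} {\sl $|\phi|\ge|t-t_0|/27$.}
We have $(1-t_0^2)^{5/2}>0.862$ and $Q'(-t_0)\ge Q'(0)>0.974$. By convexity of $Q'$ we also have $Q'(t_0)\ge Q'(0)+0.24\,Q''(0)>0.79$. Thus $A_+>0.062$ and $A_->0.05$. Since $Q$ is concave,
\begin{align*}
\frac{|\phi|}{|t-t_0|}&\ge A_+Q'(1)>0.038&&\text{for }t>t_0,\\
\frac{|\phi|}{|t-t_0|}&\ge A_-\frac{Q(1)-Q(-t_0)}{1+t_0}\ge A_-\big(Q(1)-Q(0)\big)>0.0377&&\text{for }t<t_0 .
\end{align*}
Both numbers exceed $1/27$.

\smallskip
\noindent{\bf Step 3:} {\sl $\Psi\le|t-t_0|/27$.}
The function $f(s)=\frac32\tan(s/2)$ satisfies $f'+4f\cot s+f^2=15/4$. For smooth $\omega$ it follows that
$$
(f\omega^2\sin^4s)'\le(\omega'^2+4\omega^2)\sin^4s .
$$
Integrate this over $(0,s)$, and integrate the reflected inequality over $(s,\pi)$. Since $f(s)+f(\pi-s)=3/\sin s$ and $\mu=36$, we obtain
$$
27\,\omega(s)^2\sin^3s\le\int_0^\pi(9\omega'^2+\mu\omega^2)\,d\nu .
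$$
This means that $G(s,s)\le1/(27\sin^3s)$. The maximum principle gives $G(s,s')\le G(s',s')$. With $\cos s_0=t_0$ we conclude that
$$
\Psi(s)\le\frac1{27}\int_{[s,s_0]}\sin s'\,ds'=\frac{|t-t_0|}{27}.
$$

By Steps 2 and 3 we have $\Psi\le|\phi|$. So $H\ge0$, and Proposition \ref{criterion} applies.
\end{proof}

\section{The Singular Set and Entire Minimisers}\label{cons}

\begin{thm}\label{structure}
Let $u$ be a minimiser in $\Omega\subset\R^n$, and let $0\le c\le1$.\\
(i) If $n\le6$, every singular point is superquadratic. In particular the free boundary is regular in every open set in which $u$ is of class $C^{1,1}$.\\
(ii) If $n\ge7$, the set of quadratic singular points has Hausdorff dimension at most $n-7$.\\
(iii) This set can have dimension $n-8$ if $c=1/2$ and $n\ge8$. For any $c$ it can have dimension $n-14$ if $n\ge14$.
\end{thm}
\begin{proof}
Part (i) follows from Proposition \ref{dich} and Theorem \ref{none}. Part (iii) follows from Theorems \ref{eight} and \ref{fourteen} and Lemma \ref{basic} (iv).

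For (ii), let $K_j(u)$ be the set of singular points $x$ with $\Phi_x(0+)\ge-j$. The quadratic points form the union of these sets. The sets $K_j$ are compatible with rescaling and have three further properties.
\begin{itemize}
\item If $u_i\to u$ in $C^1_{\rm loc}$ and $K_j(u_i)\ni x_i\to x$, then $x\in K_j(u)$, by (\ref{mono}).
\item Blow-up limits at points of $K_j$ are minimising cones, by Proposition \ref{dich}.
\item If $u$ is a cone and $0\neq y\in K_j(u)$, the blow-up limits at $y$ are constant in the direction $y$. Indeed, the rescalings at $y$ satisfy $y\cdot\nabla u_r=r(2u_r-x\cdot\nabla u_r)$.
\end{itemize}
So Federer's dimension reduction \cite[Appendix A]{Simon} applies. If $K_j(u)$ had dimension greater than $n-7$, there would be a minimising cone which is invariant under translations in $n-6$ independent directions. This contradicts Lemma \ref{basic} (iv) and Theorem \ref{none}.
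\end{proof}

The construction in part (ii) of the last theorem below follows the idea of Hardt and Simon \cite{HS}.

\begin{thm}\label{entire}
(i) If $n\le6$, no minimiser in $\R^n$ satisfies $|u|\le C(1+|x|^2)$.\\
(ii) If $n\ge14$, or if $n\ge8$ and $c=1/2$, there is a minimiser $U$ in $\R^n$ with $|U|\le C(1+|x|^2)$ and without singular points.
\end{thm}
\begin{proof}
(i) For such a minimiser $\Phi_0(R)$ has a finite limit as $R\to\infty$. By (\ref{mono}) and Lemma \ref{basic} (iii), a subsequence of $R^{-2}u(Rx)$ converges to a minimising cone. This contradicts Theorem \ref{none}.

(ii) We use the following comparison principle. Let $u^1,u^2\in W^{1,2}(B_1)\cap C(\overline{B_1})$ be minimisers with $u^1>u^2$ on $\partial B_1$. Then $u^1-u^2$ is positive and superharmonic. To see this, note that
$$
J(\min(u^1,u^2))+J(\max(u^1,u^2))=J(u^1)+J(u^2).
$$
So $\min(u^1,u^2)$ is a minimiser and solves (\ref{main}). Thus $u^1-\min(u^1,u^2)$ is superharmonic and positive near $\partial B_1$, and hence positive in $B_1$.

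By Lemma \ref{basic} (iv) it suffices to consider $n=8$ and $n=14$. Let $u$ be the cone from Theorem \ref{eight} or \ref{fourteen}. For $\tau>0$ let $u^\tau$ be a minimiser in $B_1$ with boundary values $u+\tau$. Then $u^\tau-u$ is superharmonic and at least $\tau$. For $0<\lambda<1$ we get $\lambda^{-2}u^\tau(\lambda x)\ge u+\lambda^{-2}\tau>u^\tau$ on $\partial B_1$. Therefore
\begin{equation}\label{star}
\lambda^{-2}u^\tau(\lambda x)\ge u^\tau(x)\qquad\text{in }B_1 .
\end{equation}
Since $u$ is the unique minimiser with its boundary values, $r_\tau^2:=u^\tau(0)\to0$ as $\tau\to0$.

The functions $r_\tau^{-2}u^\tau(r_\tau x)-u(x)$ are positive and superharmonic. They equal $1$ at the origin, and their Laplacian is bounded by $1$. Hence they are bounded by $C(1+|x|^2)$ in $B_{1/(2r_\tau)}$. Along a subsequence, $r_\tau^{-2}u^\tau(r_\tau x)$ converges to a minimiser $U$ in $\R^n$ with quadratic growth and $U(0)=1$.

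By (\ref{star}) and (\ref{main}), the functions $\lambda^{-2}U(\lambda x)-U(x)$ are non-negative and superharmonic. Dividing by $1-\lambda$ and letting $\lambda\to1$, we see that the same holds for $z=2U-x\cdot\nabla U$. Since $z(0)=2$, we have $z>0$ everywhere. In particular $\nabla U\ne0$ on $\{U=0\}$.
\end{proof}

\section{Appendix}

\noindent{\em Proof of Lemma \ref{table}:}\\
By (\ref{zonal}), the values $Z_k(\pi/4)$ for $k=1,3,4,\dots,9$ are
$$
\frac{\sqrt2}2,\quad\frac{\sqrt2}{10},\quad-\frac1{35},\quad-\frac{\sqrt2}{14},\quad-\frac2{21},\quad-\frac{\sqrt2}{30},\quad\frac1{165},\quad\frac{3\sqrt2}{110}.
$$
For larger $k$ we use
\begin{equation}\label{zbound}
|Z_k(\vartheta)|\le\frac{3}{(k+1)(k+3)\sin^2\vartheta}\sqrt{1+\frac{\cot^2\vartheta}{(k+2)^2}},
\end{equation}
which gives $|Z_k(\pi/4)|\le0.043$ for $k\ge10$.

At $\vartheta=\pi/8$ we have $Z_1\ge0.9238$, $Z_3\ge0.7074$ and $Z_4\ge0.5803$. Moreover $Z_k(\pi/8)\ge-1/8$ for all $k\ge5$, as the following three cases show.
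\begin{itemize}
\item For $k=5,6$ both terms in (\ref{zonal}) are non-negative.
\item For $7\le k\le10$ the cosine in (\ref{zonal}) is non-positive. Hence $Z_k(\pi/8)\ge-50/((k+1)(k+2)(k+3))$.
\item For $k\ge11$ the right side of (\ref{zbound}) is less than $0.1241$.
\end{itemize}
We have $64/(3\pi)=6.7906\ldots$ and $3e^{-6/25}=2.3598\ldots$, and $S_k$ is decreasing for $k\ge3$. With $C_k=S_k-0.16R_k+0.3T_k$ we arrive at the following bounds.
$$
\begin{array}{r|rrrrrrr}
k&1&3&4&5&6,\,7&8&\ge9\\ \hline
Z_k(\pi/4)\le&0.7072&0.1415&-0.0285&-0.101&-0.047&0.0061&0.043\\
R_k\ge&-2.39&6.67&9.40&10.5&9.6&8.8&8.25\\
S_k\le&-0.97&1.617&0.747&0.431&0.278&0.147&0.116\\
T_k\le&-0.14&-0.273&-0.189&1.3&1.3&1.3&1.3\\
C_k\le&-0.62&0.47&-0.81&-0.85&-0.86&-0.87&-0.81
\end{array}
$$
The quantity to be estimated is $C_k-\epsilon R_k$. For $k\ge3$ the claim follows from $R_k\ge6.6$. For $k=1$ we have $-0.62+2.39\,\epsilon\le0.47-6.6\,\epsilon$, because $\epsilon\le0.09$.\qed

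\medskip
\noindent{\em Proof of Lemma \ref{hlem}:}\\
Let $0<\alpha<2$. If a smooth function $f$ has $j$ distinct zeros in $[0,\pi/2]$, then $f''+\alpha^2f$ has at least $j-2$ distinct zeros in $(0,\pi/2)$. This is Rolle's theorem applied twice, since $y=\cos(\alpha(s-\pi/4))$ is positive and $y(f''+\alpha^2f)=(y^2(f/y)')'$.

We compute
\begin{align*}
q&:=9\pi(h''+h)=2(\pi-2s)\sin s+s-\pi\sin\tfrac{5s}3,\\
\big(q''+\tfrac{25}9q\big)'&=\tfrac{32}9(\pi-2s)\cos s+\tfrac89\sin s+\tfrac{25}9>0\qquad\text{on }[0,\pi/2].
\end{align*}
Both $h$ and $q$ vanish at $0$ and at $\pi/2$. If $h$ had two zeros in $(0,\pi/2)$, then so would $q$, and then so would the strictly increasing function $q''+\frac{25}9q$. Hence $h$ has at most one zero in $(0,\pi/2)$. Moreover
$$
h'(\pi/2)=\frac\pi{36}-\frac{5\sqrt3}{96}<0,
$$
so $h$ is positive just to the left of $\pi/2$.

It follows that $H(s_1)=\int_{s_1}^{\pi/2}h\sin s\,ds$ is either decreasing, or first increasing and then decreasing. Its minimum is therefore attained at an endpoint. Finally $H(\pi/2)=0$, and
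$$
H(0)=\frac1{32}\Big(\frac{15\sqrt3}{16}-\frac\pi4\Big)-\frac1{9\pi}\Big(\frac{\pi^2}8-\frac12\Big)>0.0261-0.0260>0 .\qed
$$

\end{document}
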